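\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dee}{\mathrm{d}}
\allowdisplaybreaks

\begin{document}

\title{Blow-up rate of sign-changing solutions to the parabolic
$p$-Laplace equation with Sobolev subcritical nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that blow-up for $\partial_tu=\Delta_pu+|u|^{q-1}u$ with $1<p<2$
is of type~I for every Sobolev subcritical exponent $q>1$.
Solutions may change sign or be vector-valued, the domain is an arbitrary
open set, and the estimate is local, with an asymptotic constant that is
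independent of the solution. For $p\ge2$ we obtain the type~I estimate in
$\R^N$ when $q>p-1$ and $(N-2)q<N+2$. The proofs use no monotonicity formula,
Liouville theorem, or maximal regularity.
\end{abstract}

\section{Introduction}

This paper is concerned with the rate at which solutions to the parabolic
$p$-Laplace equation with a power source,
\begin{equation}\tag{E}\label{E}
\partial_tu=\Delta_pu+|u|^{q-1}u\quad\mbox{in}\quad\Omega\times(0,T),
\end{equation}
can become unbounded. Here $\Omega$ is an open set in $\R^N$, $N\ge1$,
$T\in(0,\infty)$, $p>1$, $q>\max\{1,p-1\}$, and
$\Delta_pu:=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$.
The unknown $u$ takes values in $\R^M$, $M\ge1$. No sign condition is
imposed when $M=1$.

We use the exponents
\[
\beta:=\frac1{q-1},\qquad \theta:=\frac{q+1-p}{p(q-1)},\qquad
\delta:=\frac{q+1}{q-1}-N\theta .
\]
The inequality $\delta>0$ is equivalent to the Sobolev subcriticality condition
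\begin{equation}\label{sub}
(N-p)(q+1)<Np .
\end{equation}
Blow-up at time $T$ is of \emph{type~I} if
$(T-t)^\beta\|u(t)\|_{L^\infty}$ stays bounded as $t\nearrow T$, that is,
if $u$ grows no faster than the solutions to $y'=y^q$.

Whether \eqref{sub} forces type~I blow-up is a basic question, since this
bound is what makes rescaled solutions compact. For $p=2$ and $M=1$, with
the zero Dirichlet condition, the answer is known.
\begin{itemize}
\item[(A)] Assume \eqref{sub}. In $\R^N$ and in smooth convex domains,
blow-up is of type~I if $u\ge0$ or if $(3N-4)q<3N+8$, by Giga and
Kohn~\cite{GK}. Giga, Matsui, and Sasayama \cite{GMS1,GMS2} removed
these extra assumptions.
\item[(B)] Convexity is not needed. This was shown by Quittner~\cite{Q3}
for nonnegative solutions, and by Miura, Takahashi, and
Zhanpeisov~\cite{MTZ} for sign-changing solutions.
\item[(C)] The conclusion can fail when equality holds in \eqref{sub};
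see \cite{S}.
\end{itemize}
Semilinear systems are treated in \cite{Z}.

Much less is known for $p\neq2$. We refer to \cite{GP} for radial solutions
and to \cite{AT,Te} for upper bounds on nonnegative solutions of degenerate
equations under restrictions on the exponents. We know of no general type~I
estimate for sign-changing solutions. The proofs of the sign-changing results
in (A) and (B) rest on the Gaussian weighted energy of Giga and Kohn and on
maximal regularity for the heat equation, and both tools rely on the linearity
of the diffusion. The approach through Liouville theorems is also unavailable,
because \eqref{E} has nontrivial periodic stationary solutions in $\R^N$.

We answer the question for the singular range $1<p<2$ under \eqref{sub}
alone, and for a part of the degenerate range $p>2$.

The following definition covers both the Dirichlet problem ($U=\R^N$) and
local solutions with no boundary condition ($U\subset\Omega$).
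Functions in $W^{1,p}_0(\Omega)$ are extended by zero.

\begin{definition}\label{def}
Let $\Omega$, $U\subset\R^N$ be open sets and let $I$ be an open interval.
A function $u:U\times I\to\R^M$ is a \emph{solution in $U\times I$}
(relative to $\Omega$) if
\[
u\in L^\infty_{\rm loc}(U\times I),\qquad
\nabla u\in L^p_{\rm loc}(U\times I),\qquad
\partial_tu\in L^2_{\rm loc}(U\times I),
\]
and if, for almost all $t\in I$, we have $\chi u(t)\in W^{1,p}_0(\Omega)$
for all $\chi\in C_c^\infty(U)$ and
\begin{equation}\label{weak}
\int_U\left(\partial_tu\cdot\phi+|\nabla u|^{p-2}\nabla u:\nabla\phi
-|u|^{q-1}u\cdot\phi\right)\dee x=0
\end{equation}
for all bounded $\phi\in W^{1,p}_0(\Omega;\R^M)$ with compact support in $U$.
\end{definition}

A solution belongs to $C(I;L^2_{\rm loc}(U))$. Hence a bound on $|u|$ that
holds almost everywhere in a cylinder also holds on each time slice of it,
including the top one. We write $B(z,r)$ for the open ball and set
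\[
Q(z,t;h):=B(z,h^\theta)\times(t-h,t),\qquad e(u):=|\nabla u|^p+|u|^{q+1}.
\]
The letters $C$ and $c$ stand for positive constants depending only on
$N$, $M$, $p$, $q$ and on auxiliary exponents that are eventually fixed in
terms of these. They never depend on $\Omega$, $U$, or $u$.

Our first result deals with the singular case.

\begin{theorem}\label{T1}
Let $1<p<2$ and $q>1$ satisfy \eqref{sub}. There exist $C_*>0$ and $\gamma>0$,
depending only on $N$, $M$, $p$, and $q$, with the following properties.
Let $u$ be a solution in $U\times(0,T)$ relative to an arbitrary open set $\Omega$.
\begin{itemize}
\item[{\rm(1)}] For every compact set $\mathcal K\subset U$,
\[
\limsup_{t\nearrow T}\,(T-t)^{\frac1{q-1}}\|u(t)\|_{L^\infty(\mathcal K)}\le C_*.
\]
\item[{\rm(2)}] If $U=\R^N$ and $u$ is bounded in $\R^N\times(0,T')$ for every
$T'<T$, then
\begin{align}
\label{main1}
&\limsup_{t\nearrow T}\,(T-t)^{\frac1{q-1}}\|u(t)\|_{L^\infty(\R^N)}\le C_*,\\
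\label{main2}
&\sup_{0<t<T}(T-t)^{\frac1{q-1}}\|u(t)\|_{L^\infty(\R^N)}\le C_*K_0^\gamma,
\end{align}
where $K_0:=1+T^\beta\|u\|_{L^\infty(\R^N\times(0,15T/16))}$.
\end{itemize}
\end{theorem}

The second result deals with the degenerate case.

\begin{theorem}\label{T2}
Let $p\ge2$, $q>p-1$, $(N-2)q<N+2$, and $\Omega=U=\R^N$. Let $u$ be a solution
in $\R^N\times(0,T)$ which is bounded in $\R^N\times(0,T')$ for every $T'<T$.
Then \eqref{main1} and \eqref{main2} hold, with $C_*$ and $\gamma$ depending
only on $N$, $M$, $p$, and $q$.
\end{theorem}

\begin{remark}\label{R1}
(1) Theorem~\ref{T1}~(1) requires no information on $u$ near $\partial U$ or
at spatial infinity. In particular, it holds in the interior under any
boundary condition.

(2) Theorem~\ref{T2} covers all subcritical exponents $q>p-1$ if $N\le2$ or
$p=2$. For $p=2$ and $M=1$ it recovers the type~I estimate of \cite{GMS1}.
For $p>2$ and $N\ge3$, the subcritical exponents $q\ge(N+2)/(N-2)$ are not
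covered, and we leave them open.

(3) If $u$ is a solution and $\tau>0$, then
\begin{equation}\label{scale}
u_\tau(y,s):=\tau^\beta u(z+\tau^\theta y,t_0+\tau s)
\end{equation}
is a solution relative to the rescaled sets. Since $(\beta+\theta)p=(q+1)\beta$,
we have $e(u_\tau)\,\dee y\,\dee s=\tau^{\delta-1}e(u)\,\dee x\,\dee t$.
\end{remark}

Let $M=1$ and $u_0\in L^2(\Omega)\cap L^\infty(\Omega)$. By the theory of
subdifferentials and completely accretive operators \cite{B,BC}, applied with a
truncated source, the Dirichlet problem for \eqref{E} with $u(0)=u_0$ has a
unique maximal strong solution. It is a solution in $\R^N\times(0,T(u_0))$ in
the sense of Definition~\ref{def} and is bounded on compact subintervals of
$[0,T(u_0))$. If $T(u_0)<\infty$, then it is unbounded as $t\nearrow T(u_0)$.
Our theorems determine its blow-up rate, and they extend to \eqref{E} the
continuity of the blow-up time, for which we refer to \cite{Q2} when $p=2$.

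\begin{corollary}\label{C1}
Let $M=1$, and let $p$, $q$, and $\Omega$ be as in Theorem~{\rm\ref{T1}} or
as in Theorem~{\rm\ref{T2}}.
\begin{itemize}
\item[{\rm(1)}] If $T=T(u_0)<\infty$, then
\[
\beta^\beta\le\liminf_{t\nearrow T}\,(T-t)^\beta\|u(t)\|_{L^\infty(\Omega)}
\le\limsup_{t\nearrow T}\,(T-t)^\beta\|u(t)\|_{L^\infty(\Omega)}\le C_*.
\]
\item[{\rm(2)}] The map $u_0\mapsto T(u_0)\in(0,\infty]$ is continuous on
$L^2(\Omega)\cap L^\infty(\Omega)$ with respect to the $L^\infty$ norm.
\end{itemize}
\end{corollary}

The proofs have three parts.

First, we rescale so that the remaining time is of order one, and we localize
the energy by a cut-off function. Over the time in which the remaining time
shrinks by a factor $\lambda$, the localized energy grows at most by a factor
that is \emph{independent of $\lambda$}, up to an additive constant. Rescaling
again gains the factor $\lambda^\delta$. For small $\lambda$ this is a
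contraction, and it replaces the monotonicity formula. The lower bound on the
energy needed here is a local form of the classical fact that negative energy
leads to blow-up \cite{L,Ts}.

Second, we test the equation with $u(t)-u(s)$ for nearby times $t$ and $s$.
This shows that the average of the localized integral of $e(u)$ over a time
interval of length $h$ is $O(h^{-\epsilon})$ for every $\epsilon>0$. The use of
finite dissipation to control short time intervals goes back to Cazenave and
Lions~\cite{CL}. Our two-time inequality replaces the bootstrap of
Quittner~\cite{Q1}, on which \cite{GMS1,MTZ} rely.

Third, a peak of height $h^{-\beta}$ would make this average at least
$ch^{-\delta}$, which is impossible for small $h$ when $\epsilon<\delta$.

For $p<2$, the energy flux through the cut-off region is of lower order.
For $p\ge2$, we control it by enlarging the ball according to an $L^\infty$
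bound, which is then improved. Balls whose radius is a large multiple of the
self-similar length are combined with a self-improving $L^\infty$ bound in
the work of Ishige and Miyake~\cite{IM} on the fast diffusion equation with a source.

Section~2 contains the energy estimates at a fixed scale. In Section~3 we
iterate them up to the final time and prove a pointwise lemma.
Theorem~\ref{T1} is proved in Section~4, and Theorem~\ref{T2} and
Corollary~\ref{C1} in Section~5.

\section{Energy estimates for solutions to equation~\eqref{E}}

Fix an exponent $k\ge2$ such that
\begin{equation}\label{k}
k\ge\kappa:=\frac{p(q+1)}{q+1-p},\qquad\mbox{and}\qquad
k\ge\frac{2p}{2-p}\quad\mbox{if }p<2.
\end{equation}
In this section, $u$ is a solution in $U\times(-2,0)$, $R\ge1$, and
$\overline{B(0,R)}\subset U$. Constants may depend on $k$ but not on $R$.
Integrals in $x$ are taken over $B(0,R)$. Set
\[
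\zeta(x):=\Big(1-\frac{|x|}{R}\Big)_+,\qquad \psi:=R^{-N}\zeta^k,\qquad
H[v]:=\int\psi\,e(v)\,\dee x,
\]
and
\[
G(t):=\int\psi|\nabla u|^p\,\dee x,\qquad
X(t):=\int\psi|u|^{q+1}\,\dee x,\qquad
D(t):=\int\psi|\partial_tu|^2\,\dee x,
\]
\[
H(t):=H[u(t)]=G(t)+X(t),\qquad E(t):=\frac{G(t)}p-\frac{X(t)}{q+1}.
\]
We call $t$ \emph{regular} if $\nabla u(t)\in L^p_{\rm loc}(U)$,
$\partial_tu(t)\in L^2_{\rm loc}(U)$, and the last two conditions of
Definition~\ref{def} hold at $t$. Almost every time is regular.
Finally, put $\sigma:=(q+1)/(2q)\in(0,1)$.

\begin{lemma}\label{L1}
Let $t$ and $s$ be regular times. Then
\begin{align}
\label{two}
H(t)&\le C\,E(t)_++C(1+H(s))
+c_0^{-1}\int\psi\,\partial_tu(t)\cdot(u(t)-u(s))\,\dee x,\\
\label{one}
H(t)&\le C_1E(t)+C\left(1+D(t)^\sigma\right),
\end{align}
with constants $c_0$, $C_1>0$. Moreover, if $K\ge1$ and $|u|\le K$ in
$B(0,R)\times(-2,-1)$, then
\begin{equation}\label{cacc}
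\int_{-2}^{-1}H(t)\,\dee t\le CK^{q+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=0$ or $v=u(s)$. Taking $\phi=\psi(u(t)-v)$ in \eqref{weak}, we get
\begin{align*}
&\left|\int\psi\,\partial_tu\cdot(u-v)\,\dee x+G-X\right|\\
&\qquad\le\int\psi\left(|\nabla u|^{p-1}|\nabla v|+|u|^q|v|\right)\dee x
+kR^{-N}\int\zeta^{k-1}|\nabla u|^{p-1}|u-v|\,\dee x .
\end{align*}
Since $\frac{p-1}p+\frac1{q+1}+\frac1\kappa=1$ and $k\ge\kappa$, we have
\[
\zeta^{k-1}|\nabla u|^{p-1}|u-v|
\le\left(\zeta^k|\nabla u|^p\right)^{\frac{p-1}p}
\left(\zeta^k|u-v|^{q+1}\right)^{\frac1{q+1}},
\]
and the two exponents on the right add up to less than one.
Young's inequality therefore gives, for every $\eta>0$,
\begin{equation}\label{basic}
\left|\int\psi\,\partial_tu\cdot(u-v)\,\dee x+G-X\right|
\le\eta H+C_\eta(1+H[v]).
\end{equation}
Fix $\mu\in(p,q+1)$. Then $\mu E-G+X\ge2c_0H$ for some $c_0>0$, and
\eqref{basic} with $\eta=c_0$ yields
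\[
c_0H\le\mu E+\int\psi\,\partial_tu\cdot(u-v)\,\dee x+C(1+H[v]).
\]
The choice $v=u(s)$ gives \eqref{two}. The choice $v=0$ gives \eqref{one}, because
\[
\int\psi\,\partial_tu\cdot u\,\dee x\le CD^{\frac12}X^{\frac1{q+1}}
\le\frac{c_0}2H+CD^\sigma .
\]
Finally, \eqref{basic} with $v=0$ and $\eta=1/2$ shows that
$H\le4X-\frac{\dee}{\dee t}\int\psi|u|^2\,\dee x+C$.
Integration in time proves \eqref{cacc}.
\end{proof}

The energy flux is controlled by the pointwise condition
\begin{equation}\tag{F}\label{F}
R^{-2}\zeta^{k-2}|\nabla u|^{2p-2}\le\zeta^k|\nabla u|^p+1 .
\end{equation}
If $p<2$, then \eqref{F} always holds in $B(0,R)$. Indeed, by \eqref{k},
\[
\zeta^{k-2}|\nabla u|^{2p-2}
=\zeta^{\frac{k(2-p)}p-2}\left(\zeta^k|\nabla u|^p\right)^{\frac{2p-2}p}
\le\zeta^k|\nabla u|^p+1 .
\]
If $p\ge2$, then
$\zeta^{k-2}|\nabla u|^{2p-2}=(\zeta^k|\nabla u|^p)^{1-2/k}|\nabla u|^{2\varrho}$,
where
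\[
\varrho:=\frac{p-2}2+\frac pk .
\]
In this case \eqref{F} holds wherever $|\nabla u|^\varrho\le R$.

\begin{lemma}\label{L2}
Assume that \eqref{F} holds almost everywhere in $B(0,R)\times J$, where
$J\subset(-2,0)$ is an open interval. Then $E$, after a modification on a null
set, is locally absolutely continuous in $J$, and
\begin{equation}\label{energy}
E'+\tfrac14D\le C_2E+C_3\quad\mbox{almost everywhere in }J,
\end{equation}
with constants $C_2$, $C_3>0$.
\end{lemma}

\begin{proof}
Set $g:=\psi(|u|^{q-1}u-\partial_tu)-|\nabla u|^{p-2}(\nabla u)\nabla\psi$.
By \eqref{F}, $g$ belongs to $L^2_{\rm loc}(J;L^2(B(0,R)))$. For regular times
$t$ and $s$, the convexity of $\xi\mapsto|\xi|^p$ and \eqref{weak} with
$\phi=\psi(u(t)-u(s))$, used at $t$ and at $s$, give
\[
\int g(s)\cdot(u(t)-u(s))\,\dee x\le\frac{G(t)-G(s)}p
\le\int g(t)\cdot(u(t)-u(s))\,\dee x .
\]
Put $s=t-h$ and divide by $h>0$. As $h\to0$, both outer terms converge in
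$L^1_{\rm loc}(J)$ to $\int g\cdot\partial_tu\,\dee x$. This function is
therefore the distributional derivative of $G/p$. Since $u$ is locally bounded,
we also have $X'=(q+1)\int\psi|u|^{q-1}u\cdot\partial_tu\,\dee x$.
Hence, by \eqref{F},
\begin{align*}
E'&=-D-\int|\nabla u|^{p-2}\big((\nabla u)\nabla\psi\big)\cdot\partial_tu\,\dee x\\
&\le-\frac D2+\frac{k^2}2R^{-N-2}\int\zeta^{k-2}|\nabla u|^{2p-2}\,\dee x
\le-\frac D2+C(H+1).
\end{align*}
We insert \eqref{one} and absorb $CD^\sigma$, using $\sigma<1$.
This proves \eqref{energy}.
\end{proof}

In the next two lemmas we let $\lambda\in(0,1/2]$ and assume that
\begin{equation}\label{hyp}
\mbox{\eqref{F} holds a.e.\ in }B(0,R)\times(-2,-\lambda/8),\qquad
A:=1+\int_{-2}^{-1}H(t)\,\dee t<\infty .
\end{equation}
Constants that may depend on $\lambda$ carry the subscript $\lambda$.

\begin{lemma}\label{L3}
Assume \eqref{hyp}. Then
\begin{equation}\label{ED}
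\sup_{-1\le t\le-\lambda/4}E(t)\le CA,\qquad
\int_{-1}^{-\lambda/4}D(t)\,\dee t\le C_\lambda A.
\end{equation}
Furthermore, there is a constant $C_4$, independent of $\lambda$, such that
\begin{equation}\label{step}
\frac1\lambda\int_{-2\lambda}^{-\lambda}H(t)\,\dee t\le C_4A+C_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
There is $t_0\in(-2,-1)$ with $E(t_0)\le H(t_0)\le A$. Thus \eqref{energy} and
Gronwall's inequality give the first estimate in \eqref{ED}.

We next bound $E$ from below. Since $H\ge0$, it follows from \eqref{one} and
\eqref{energy} that there is a constant $E_*>0$ such that
\[
D\ge c|E|^{1/\sigma}\quad\mbox{and}\quad E'\le-\tfrac14D
\qquad\mbox{almost everywhere in }\{E\le-E_*\}.
\]
Suppose that $E(t)<-E_*$ for some $t\in[-1,-\lambda/4]$. Then $E$ decreases in
$[t,-\lambda/8)$, and $(|E|^{1-1/\sigma})'\le-c$ there. As $|E|^{1-1/\sigma}$
remains positive, we obtain $|E(t)|^{1-1/\sigma}\ge c\lambda/8$.
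Consequently $E\ge-C_\lambda$ in $[-1,-\lambda/4]$. Integrating \eqref{energy}
over this interval gives the second estimate in \eqref{ED}.

Finally, \eqref{one}, \eqref{ED}, and Jensen's inequality yield
\[
\frac1\lambda\int_{-2\lambda}^{-\lambda}H\,\dee t\le CA+C_\lambda A^\sigma
\le(C+1)A+C_\lambda,
\]
which is \eqref{step}.
\end{proof}

\begin{lemma}\label{L4}
Assume \eqref{hyp}, and let $\epsilon>0$. Then
\[
\frac1h\int_{t_1-h}^{t_1}H(t)\,\dee t\le C_{\lambda,\epsilon}\,A\,h^{-\epsilon}
\]
for $t_1\in[-1/2,-\lambda/4]$ and $h\in(0,1/2]$.
\end{lemma}

\begin{proof}
Denote the left-hand side by $a(h)$, and let $L>1$ be chosen below.
By \eqref{one} and \eqref{ED}, we have $a(1/2)\le C_\lambda A$. Hence
\begin{equation}\label{start}
a(h)\le L\,a(1/2)\le C_\lambda LA\quad\mbox{for}\quad\frac1{2L}\le h\le\frac12 .
\end{equation}
Now let $h<1/(2L)$. Choose a regular time $s\in(t_1-Lh,t_1)$ with $H(s)\le a(Lh)$.
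By \eqref{ED},
\begin{align*}
\int_{t_1-h}^{t_1}\int\psi\,\partial_tu(t)\cdot(u(t)-u(s))\,\dee x\,\dee t
&\le\frac12\int\psi|u(t_1)-u(s)|^2\,\dee x\\
&\le\frac{Lh}2\int_s^{t_1}D\,\dee t\le C_\lambda LhA .
\end{align*}
Averaging \eqref{two} over $t\in(t_1-h,t_1)$, we obtain
\[
a(h)\le C_5\,a(Lh)+C_\lambda LA,
\]
where $C_5$ does not depend on $L$. Fix $L>1$ such that $C_5L^{-\epsilon}\le1/2$.
Then $b(h):=h^\epsilon a(h)$ satisfies $b(h)\le\frac12b(Lh)+C_\lambda LA$.
Starting from \eqref{start}, induction over the intervals
$[L^{-j-1}/2,L^{-j}/2]$ gives $b(h)\le2C_\lambda LA$ for all $h\in(0,1/2]$.
\end{proof}

\section{Estimates near the final time}

Assume \eqref{sub}, so that $\delta>0$. With $C_4$ as in \eqref{step}, we fix
$\lambda\in(0,1/2]$ once and for all such that
\begin{equation}\label{lam}
C_4\lambda^{\delta/2}\le1 .
\end{equation}
For a solution $u$ in $U\times(0,T)$, $R\ge1$, $0<\tau<T/2$, and
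$\overline{B(z,R\tau^\theta)}\subset U$, define
\[
A(z,\tau):=1+\tau^{\delta-1}R^{-N}\int_{T-2\tau}^{T-\tau}\int_U
\Big(1-\frac{|x-z|}{R\tau^\theta}\Big)_+^ke(u)\,\dee x\,\dee t<\infty .
\]
This is the number $A$ in \eqref{hyp} for the function $u_\tau$ in
\eqref{scale} with $t_0=T$. The following proposition is the main step in the
proofs of both theorems.

\begin{proposition}\label{P1}
Assume \eqref{sub} and let $\epsilon>0$. Let $u$ be a solution in $U\times(0,T)$,
$R\ge1$, $0<\tau_0<T/2$, and $\overline{B(z,R\tau_0^\theta)}\subset U$.
If $p\ge2$, assume in addition that, for some $\Gamma>0$,
\begin{equation}\label{grad}
|\nabla u|\le\Gamma(T-t)^{-\beta-\theta}\ \mbox{ a.e.\ in }U\times(T-2\tau_0,T),
\qquad R\ge\Big[\Gamma\,(8/\lambda)^{\beta+\theta}\Big]^\varrho .
\end{equation}
Then, for $0<h\le\tau\le\tau_0/2$,
\begin{equation}\label{morrey}
h^{\delta-1}\iint_{Q(z,T-\tau;h)}|u|^{q+1}\,\dee x\,\dee t
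\le C_\epsilon R^N\left[1+\Big(\frac\tau{\tau_0}\Big)^{\frac\delta2}A(z,\tau_0)\right]
\Big(\frac h\tau\Big)^{\delta-\epsilon}.
\end{equation}
\end{proposition}

\begin{proof}
Set $\tau_j:=\lambda^j\tau_0$, and let $u_j:=u_{\tau_j}$ be given by
\eqref{scale} with $t_0=T$. Each $u_j$ satisfies \eqref{hyp}. This is automatic
for $p<2$. For $p\ge2$, it follows from \eqref{grad}, which gives
$|\nabla u_j|\le\Gamma|s|^{-\beta-\theta}\le R^{1/\varrho}$ for $s\in(-2,-\lambda/8)$.

The cut-off function in $A(z,\tau_{j+1})$ is bounded above by the one in
$A(z,\tau_j)$. Hence, by \eqref{step} and \eqref{lam},
\[
A(z,\tau_{j+1})\le1+\lambda^{\delta-1}\int_{-2\lambda}^{-\lambda}H[u_j(s)]\,\dee s
\le\lambda^{\delta/2}A(z,\tau_j)+C .
\]
It follows that
\begin{equation}\label{Aj}
A(z,\tau_j)\le(\tau_j/\tau_0)^{\delta/2}A(z,\tau_0)+C,\qquad j=0,1,2,\dots.
\end{equation}
Choose $j\ge0$ with $\lambda\tau_j/2<\tau\le\tau_j/2$. We apply Lemma~\ref{L4}
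to $u_j$, with $t_1=-\tau/\tau_j$ and with $h/\tau_j\le1/2$ in place of $h$.
Since $\psi\ge R^{-N}(1-2^{-\theta})^k$ in $B(0,(h/\tau_j)^\theta)$, we obtain
\[
\tau_j^{\delta-1}R^{-N}\iint_{Q(z,T-\tau;h)}|u|^{q+1}\,\dee x\,\dee t
\le C_\epsilon A(z,\tau_j)\Big(\frac h{\tau_j}\Big)^{1-\epsilon}.
\]
As $2\tau\le\tau_j<2\tau/\lambda$, this and \eqref{Aj} imply \eqref{morrey}.
\end{proof}

To pass from \eqref{morrey} to pointwise bounds, we use a lemma of De~Giorgi
type (compare \cite{D}). We give a proof that works for systems and for all $p>1$.

\begin{lemma}\label{DG}
There is $\eta_0=\eta_0(N,M,p,q)>0$ with the following property.
Let $u$ be a solution in $U\times I$, $t_1\in I$, and
$Q:=Q(z,t_1;h)\subset U\times I$. If
\[
|u|\le h^{-\beta}\ \mbox{ in }Q\qquad\mbox{and}\qquad
h^{\delta-1}\iint_Q|u|^{q+1}\,\dee x\,\dee t\le\eta_0,
\]
then $|u|\le h^{-\beta}/2$ in $Q(z,t_1;h/2)$.
\end{lemma}

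\begin{proof}
By \eqref{scale}, we may assume that $z=0$, $t_1=0$, and $h=1$. For $j\ge0$, set
\[
Q_j:=Q\big(0,0;\tfrac12+2^{-j-1}\big),\qquad
v_j:=\big(|u|^2-\tfrac14+2^{-j-3}\big)_+,
\]
and let $Y_j$ be the measure of $Q_j\cap\{v_j>0\}$. Note that $0\le v_j\le1$ in $Q$.
Let $\chi$ be a smooth function with $0\le\chi\le1$ which equals $1$ in $Q_{j+1}$,
vanishes near the parabolic boundary of $Q_j$, and satisfies
$|\nabla\chi|+|\partial_t\chi|\le C2^j$.

We take $\phi=\chi^pv_ju$ in \eqref{weak}. We have
$v_j\,u\cdot\partial_tu=\frac14\partial_t(v_j^2)$. The term containing
$\nabla v_j$ equals $\frac12\chi^p|\nabla u|^{p-2}|\nabla v_j|^2\ge0$.
Since $|u|\le1$, it follows that
\[
|\nabla u|^{p-2}\nabla u:\nabla\phi
\ge\tfrac12\chi^pv_j|\nabla u|^p-Cv_j|\nabla\chi|^p .
\]
Therefore, with $w:=\chi^pv_j^2$,
\[
\sup_t\int w\,\dee x+\iint_{Q_j}\chi^pv_j|\nabla u|^p\,\dee x\,\dee t\le C2^{pj}Y_j .
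\]
Moreover, $|\nabla w|\le4\chi^pv_j|\nabla u|+p|\nabla\chi|v_j^2$ and
$|\nabla u|\le1+|\nabla u|^p$. Thus $\iint_{Q_j}|\nabla w|\le C2^{pj}Y_j$.
By H\"older's inequality and the Sobolev inequality in $W^{1,1}_0$,
\[
\iint_{Q_j}w^{1+\frac1N}\,\dee x\,\dee t
\le C\Big(\sup_t\int w\,\dee x\Big)^{\frac1N}\iint_{Q_j}|\nabla w|\,\dee x\,\dee t
\le C\left(2^{pj}Y_j\right)^{1+\frac1N}.
\]
On $Q_{j+1}\cap\{v_{j+1}>0\}$ we have $w\ge4^{-j-4}$. Hence
\[
Y_{j+1}\le C\big(2^{(p+2)j}Y_j\big)^{1+\frac1N},\qquad
Y_0\le8^{\frac{q+1}2}\eta_0 .
\]
If $\eta_0$ is small enough, then $Y_j\to0$. This means that $|u|^2\le1/4$
in $Q(0,0;1/2)$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}

Let $1<p<2$. We fix $k$ as in \eqref{k} and use Proposition~\ref{P1} with
$R=1$ and $\epsilon=\delta/2$. The theorem follows from a local estimate.

\begin{proposition}\label{P2}
Let $1<p<2$ and $q>1$ satisfy \eqref{sub}. Let $u$ be a solution in
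$U\times(0,T)$, $0<\tau_0<T/2$, and $\overline{B(x_0,2\tau_0^\theta)}\subset U$.
Set
\[
A_0:=\sup_{|z-x_0|\le\tau_0^\theta}A(z,\tau_0).
\]
Then, for $0<\tau\le\tau_0/4$,
\begin{equation}\label{local}
\tau^\beta\|u(T-\tau)\|_{L^\infty(B(x_0,(\tau/2)^\theta))}
\le C\left[1+\Big(\frac\tau{\tau_0}\Big)^{\frac\delta2}A_0\right]^{\frac{2\beta}\delta}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda$ be the expression in square brackets. For $r\in[1/2,1]$, set
\[
Q^r:=Q(x_0,T-\tau;r\tau),\qquad S(r):=\tau^\beta\|u\|_{L^\infty(Q^r)}<\infty .
\]
If $(z,t_1)\in Q^1$, then $\tau\le T-t_1\le2\tau\le\tau_0/2$ and
$\overline{B(z,\tau_0^\theta)}\subset U$. Proposition~\ref{P1} thus gives
\begin{equation}\label{m2}
h^{\delta-1}\iint_{Q(z,t_1;h)}|u|^{q+1}\,\dee x\,\dee t
\le C_6\Lambda\Big(\frac h\tau\Big)^{\frac\delta2}
\quad\mbox{for }(z,t_1)\in Q^1,\ 0<h\le\tau .
\end{equation}

Let $1/2\le r<r'\le1$ and $\gamma_1:=\beta\max\{1,1/\theta\}$. We claim that
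\begin{equation}\label{half}
S(r)\le\tfrac12S(r')+C(r'-r)^{-\gamma_1}+C\Lambda^{2\beta/\delta}.
\end{equation}
We may assume that $S(r')>0$. Put $h:=\tau S(r')^{-1/\beta}$, so that
$|u|\le h^{-\beta}$ in $Q^{r'}$. Suppose first that
\begin{equation}\label{three}
\frac h\tau\le r'-r,\qquad
\Big(\frac h\tau\Big)^\theta\le(r')^\theta-r^\theta,\qquad
C_6\Lambda\Big(\frac h\tau\Big)^{\frac\delta2}\le\eta_0 .
\end{equation}
Then $Q(z,t_1;h)\subset Q^{r'}$ for every $(z,t_1)\in Q^r$. By \eqref{m2} and
Lemma~\ref{DG}, we have $|u|\le h^{-\beta}/2$ in each of the cylinders
$Q(z,t_1;h/2)$. These open cylinders cover $Q^r$, and so $S(r)\le S(r')/2$.
If one of the conditions in \eqref{three} fails, then
$S(r')=(h/\tau)^{-\beta}$ is bounded by the last two terms of \eqref{half}.
Since $S(r)\le S(r')$, the claim follows in this case too.

Choose $\omega\in(0,1)$ with $\omega^{-\gamma_1}<2$, and iterate \eqref{half}
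along $r_j:=1-\omega^j/2$. Since $S$ is bounded, we obtain
\[
S(1/2)\le C\sum_{j=0}^\infty2^{-j}\left(\omega^{-j\gamma_1}+\Lambda^{2\beta/\delta}\right)
\le C\Lambda^{2\beta/\delta}.
\]
This implies \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
For a compact set $\mathcal K\subset U$, one value of $\tau_0$ works for all
$x_0\in\mathcal K$, and $A_0$ is bounded uniformly for $x_0\in\mathcal K$.
Letting $\tau\to0$ in \eqref{local} proves assertion~(1).

For assertion~(2), take $\tau_0=T/4$. By \eqref{scale} and \eqref{cacc},
we have $A(z,\tau_0)\le CK_0^{q+1}$ for all $z\in\R^N$. Hence \eqref{local}
gives \eqref{main1}, and it gives the bound in \eqref{main2} for $t\ge15T/16$
with $\gamma=\max\{1,2\beta(q+1)/\delta\}$. For $t<15T/16$, that bound follows
from the definition of $K_0$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}

We use the interior gradient estimate for the $p$-Laplace system.
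Let $p\ge2$, and let $w$ be a weak solution to $\partial_tw-\Delta_pw=V$ in
$B(0,1)\times(-1,0)$ with $|w|\le1$ and $|V|\le1$. Then
\begin{equation}\label{lip}
|\nabla w|\le C(N,M,p)\quad\mbox{a.e.\ in }B(0,1/2)\times(-1/2,0).
\end{equation}
This is the local bound for $\nabla w$ in terms of $\|\nabla w\|_{L^p}$ and $V$
(see \cite[Chapter~VIII]{D} and \cite{KM}), combined with Caccioppoli's
inequality. The case $N=1$ follows by adding a dummy variable.

\begin{proof}[Proof of Theorem~\ref{T2}]
A direct computation gives
\[
(q-1)\delta-\frac{N(q+1)(p-2)}{2p}=\frac{N+2-(N-2)q}2>0 .
\]
In particular $\delta>0$. We may therefore fix a large $k$ satisfying \eqref{k}
and a small $\epsilon>0$ such that
\[
\nu:=(q-1)(\delta-\epsilon)-\frac{N(q+1)\varrho}p>0 .
\]

\noindent\underline{Step 1.}
Let $T=1$, and assume that
\begin{equation}\label{K}
|u|\le K(1-t)^{-\beta}\quad\mbox{in }\R^N\times(0,1)
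\end{equation}
for some $K\ge1$. We show that there is a constant $C_7$ such that, for
$0<\tau\le1/8$,
\begin{equation}\label{improve}
K^\nu\ge C_7\left(1+\tau^{\delta/2}K_0^{q+1}\right)
\quad\Longrightarrow\quad
\tau^\beta\|u(1-\tau)\|_{L^\infty(\R^N)}\le\frac K2 .
\end{equation}
For $z\in\R^N$ and $0<\tau<1/2$, set $h:=\tau K^{-(q-1)}\le\tau$.
By \eqref{K}, we have $|u|\le h^{-\beta}$ in $Q(z,1-\tau;h)$.
We rescale this cylinder by \eqref{scale} and apply \eqref{lip}.
Since $z$ and $\tau$ are arbitrary, we obtain
\[
|\nabla u|\le CK^{\frac{q+1}p}(1-t)^{-\beta-\theta}
\quad\mbox{a.e.\ in }\R^N\times(1/2,1).
\]
Thus \eqref{grad} holds with $\tau_0=1/4$ and $R=CK^{(q+1)\varrho/p}\ge1$.
By \eqref{cacc}, we have $A(z,1/4)\le CK_0^{q+1}$, uniformly in $z$ and $R$.
For $\tau\le1/8$, Proposition~\ref{P1} now yields
\[
h^{\delta-1}\iint_{Q(z,1-\tau;h)}|u|^{q+1}\,\dee x\,\dee t
\le CK^{-\nu}\left(1+\tau^{\delta/2}K_0^{q+1}\right).
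\]
Implication \eqref{improve} follows from Lemma~\ref{DG}.

\medskip
\noindent\underline{Step 2.}
We prove \eqref{main2}. Suppose first that $u$ is bounded in $\R^N\times(0,T)$.
By scaling, we may take $T=1$. Then
\[
K:=\sup_{0<t<1}(1-t)^\beta\|u(t)\|_{L^\infty(\R^N)}<\infty .
\]
Assume that $K\ge2K_0$ and $K^\nu\ge2C_7K_0^{q+1}$. Then
$(1-t)^\beta\|u(t)\|_{L^\infty(\R^N)}\le K/2$ for $t\ge7/8$ by \eqref{improve},
and for $t<7/8$ by the definition of $K_0$. This contradicts the definition of $K$.
Hence $K\le CK_0^\gamma$ with $\gamma:=\max\{1,(q+1)/\nu\}$.

In general, we apply this bound on $(0,T')$ with $T'<T$. The constant $K_0$
associated with $T'$ is at most the one associated with $T$. Letting
$T'\nearrow T$ gives \eqref{main2}.

\medskip
\noindent\underline{Step 3.}
We prove \eqref{main1}. Let $K_\infty$ be its left-hand side, which is finite by
Step~2. Suppose that $K_\infty>\max\{1,C_7^{1/\nu}\}$, and set $K:=3K_\infty/2$.
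After restricting $u$ to an interval $(T_0,T)$ and rescaling this interval to
$(0,1)$, we have \eqref{K}. The hypothesis in \eqref{improve} then holds for all
small $\tau$. Hence $K_\infty\le K/2=3K_\infty/4$, which is absurd.
Therefore $K_\infty\le\max\{1,C_7^{1/\nu}\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
By complete accretivity \cite{BC}, any two solutions satisfy
\begin{equation}\label{acc}
\|u(t)-v(t)\|_\infty\le\|u(s)-v(s)\|_\infty
+\int_s^t\big\||u|^{q-1}u-|v|^{q-1}v\big\|_\infty\,\dee t'
\end{equation}
for $0\le s<t$ in their common interval of existence.

Take $v=0$ and compare with $y'=y^q$. If
$\|u(s)\|_\infty<\beta^\beta(T-s)^{-\beta}$ for some $s<T$, then $u$ stays
bounded up to $T$, which is impossible. Together with \eqref{main1}, this
proves assertion~(1).

Let $u_{0,n}\to u_0$ in $L^\infty(\Omega)$, let $u_n$ be the corresponding
solutions, and set $T:=T(u_0)$. By \eqref{acc} and Gronwall's inequality,
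$\liminf_nT(u_{0,n})\ge T$, and $u_n\to u$ uniformly on compact subintervals of
$[0,T)$. Suppose that $T<\infty$ and that, along a subsequence,
$T(u_{0,n})>T'$ for some $T'\in(T,16T/15)$. Since $15T'/16<T$, the functions
$u_n$ are uniformly bounded on $(0,15T'/16)$ for large $n$. By \eqref{main2},
with $T'$ in place of $T$, they are uniformly bounded on $(0,T)$.
Then $u$ is bounded on $(0,T)$, a contradiction. This proves assertion~(2).
\end{proof}

\end{document}
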